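\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\hgt}{ht}
\begin{document}

\title[A probabilistically critical Gibbs flow on the 3d torus]{Almost sure global well posedness for the dispersion managed cubic Schr\"odinger equation on the 3d torus: a probabilistically critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Gibbs measure evolution of the defocusing cubic Schr\"odinger equation on $\T^3$ when the nonlinearity is averaged along the free flow over an arbitrarily short time window. This class contains the dispersion managed equation and the resonant system of the cubic NLS. No symmetry is imposed, and the problem is critical for the probabilistic scaling: the first Picard iterate is as rough as the data. We prove that the truncated solutions converge for all times, that the limit is a measure preserving flow, and that it is the only solution whose laws are dominated by the Gibbs measure. The main estimate bounds the growth rate of the linearized equation at frequency cutoff $N$ by $\log N\log\log N$.
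\end{abstract}
\maketitle

\section{Introduction}

Bourgain and Bulut \cite{BB} proved almost sure global well posedness for the radial cubic nonlinear Schr\"odinger equation (NLS) on the unit ball of $\R^3$, with data distributed according to the Gibbs measure. In place of a fixed point argument, they used the invariance of the truncated measures to show that errors at frequency cutoff $N$ grow at a rate $O(\log N)$. In this paper we carry out such a program in three dimensions with no symmetry assumption.

We consider, on $\T^3=(\R/2\pi\Z)^3$ with normalized measure, the equation
\begin{equation}\label{eq}
iu_t+\Delta u=F(u),\qquad F(u)=\int_\R\eta(s)\,e^{-is\Delta}\mathcal N(e^{is\Delta}u)\,ds,
\end{equation}
where $\mathcal N(f)=(|f|^2-2\int|f|^2)f$ is the usual renormalized cubic term. Throughout, $\eta\geq0$ is a compactly supported function of bounded variation with $\kappa:=\int\eta>0$. In Fourier variables,
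\begin{equation}\label{fourier}
F(u)_k=\sum_{\substack{m+n=k+l\\ m\neq k,l}}a(\Omega)\,u_mu_n\overline{u_l}-\kappa|u_k|^2u_k,
\end{equation}
where
$$
\Omega=|m|^2+|n|^2-|k|^2-|l|^2,\qquad a(\Omega)=\int\eta(s)e^{-is\Omega}ds .
$$
The choice $\eta=\ell^{-1}1_{[0,\ell]}$, with any $\ell>0$, gives the dispersion managed equation of Gabitov and Turitsyn \cite{GT,ZGJT}. For $\ell=\pi$ only the terms with $\Omega=0$ remain, and $e^{-it\Delta}u$ solves the \emph{resonant system} of the cubic NLS, which describes its weakly nonlinear regime; see \cite{CKSTT,FGH} for the two dimensional analogue. The cubic NLS itself corresponds to $\eta=\delta_0$.

On $\T$ and $\T^2$, Gibbs measure evolutions for NLS were constructed by Bourgain \cite{B94,B96} and, for all odd powers on $\T^2$, by Deng, Nahmod and Yue \cite{DNY1}. On $\T^3$ they were obtained for the Hartree equation with a potential of order $-\beta$, for $\beta>2$ in \cite{B97} and for $\beta$ larger than some $\beta_0<1$ in \cite{DNY3}. For the cubic wave equation on $\T^3$, see \cite{BDNY}. Invariant measures for a two dimensional resonant system are studied in \cite{GHT}.

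These well posedness results are subcritical for the probabilistic scaling of \cite{DNY1,DNY2}, in the sense that interactions of comparable frequencies gain regularity. The radial problem of \cite{BB} is borderline, but Burq, Camps, Sun and Tzvetkov \cite{BCST} showed that the borderline term there can be removed by a gauge transformation. For the cubic NLS on $\T^3$ there is no gain, and this criticality is singled out in \cite{DNY3} as the reason why new techniques are needed. For the critical but integrable problem of white noise on the circle, see \cite{WN}.

Equation \eqref{eq} is critical in the same way as the cubic NLS on $\T^3$. Gibbs data have $|u_k|\approx\jb k^{-1}$. For large $k$ there are $\gtrsim|k|^4$ pairs of nonzero orthogonal vectors $m-k$, $n-k$ of length at most $|k|/4$. Each gives a term in \eqref{fourier} with coefficient $a(0)=\kappa$ and variance $\approx|k|^{-6}$. So the $k$th coefficient of the first Picard iterate has size $\gtrsim|t|\jb k^{-1}$, and this comes from distinct modes of comparable frequency. We know of no earlier construction of a Gibbs flow for a nonintegrable Schr\"odinger equation in this regime.

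Our argument has the following steps.
\begin{itemize}
\item[(i)] We construct the Gibbs measure and obtain bounds for the truncated flows that are uniform in the cutoff.
\item[(ii)] We show that the linearized truncated flow grows in $L^2$ at a rate $O(\log N\log\log N)$. This is a random matrix estimate at a fixed time, which invariance transports to all times.
\item[(iii)] We show that the frequencies above $N$ change an observable of the lower frequencies by a negative power of $N$, times the $L^2$ norm of its gradient.
\item[(iv)] We combine (ii) and (iii) on intervals of length $c/\log\log N$, changing the cutoff at each step. The lengths of these intervals have a divergent sum.
\end{itemize}

\subsection{Finite dimensional model and the Gibbs measure}

Let $\Pi_N$ be the projection onto the frequencies $|k|\leq N$, and let $E_N$ be its range. We denote by $u_N(t)=\Phi_t^N\Pi_N\phi$ the solution of
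\begin{equation}\label{trunc}
iu_t+\Delta u=\Pi_NF(u),\qquad u(0)=\Pi_N\phi .
\end{equation}
This is a Hamiltonian system on $E_N$. It conserves $\|u\|_2$ and $\|\nabla u\|_2^2+W(u)$, where
$$
W(u)=\frac12\int\eta(s)\|e^{is\Delta}u\|_4^4\,ds-\kappa\|u\|_2^4 .
$$
Let $\gamma$ be the law of $\sum_k\jb k^{-1}g_ke^{ikx}$, with independent standard complex Gaussians $g_k$. Put
$$
\mathcal M_N=\|\Pi_Nu\|_2^2-\sum_{|k|\le N}\jb k^{-2},\qquad V_N=W(\Pi_Nu)+\kappa\mathcal M_N^2,
$$
and $d\mu_N=Z_N^{-1}e^{-V_N}d\gamma$. The function $V_N$ is exactly the Wick ordering of the quartic energy $\frac12\int\eta\|e^{is\Delta}\Pi_Nu\|_4^4ds$. By Liouville's theorem, the projection of $\mu_N$ to $E_N$ is invariant under $\Phi_t^N$.

We show in Section 3 that $\mu_N$ converges in total variation to the \emph{Gibbs measure} $\mu$, which is equivalent to $\gamma$, and that $F(\Pi_Nu)$ converges in $L^2(\gamma;H^{-1})$. This limit defines $F(u)$. Solutions of \eqref{eq} are understood in time-integrated form, one Fourier coefficient at a time.

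\begin{mainthm}
For $\mu$-almost every $\phi$ there is a function $u(t)=\Phi_t\phi$, belonging to $C(\R;H^s(\T^3))$ for all $s<-\frac12$, with the following properties.
\begin{enumerate}
\item For every $T<\infty$ and $s<-\frac12$ there is $\theta>0$ such that
$$
\mu\Big(\sup_{|t|\leq T}\|u_N(t)-u(t)\|_{H^s}>e^{-(\log N)^\theta}\Big)\lesssim e^{-(\log N)^\theta}.
$$
In particular $u_{2^j}\to u$ almost surely.
\item The function $u$ solves \eqref{eq} with $u(0)=\phi$. Each $\Phi_t$ preserves $\mu$, and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost everywhere.
\item Let $v$ be a random solution of \eqref{eq} on an interval containing $0$, continuous with values in distributions. If the law of $v(t)$ is at most $C_0\mu$ for some $C_0$ and all $t$, then $v(t)=\Phi_t(v(0))$ almost surely.
\end{enumerate}
In the resonant case $\eta=\pi^{-1}1_{[0,\pi]}$, the same statements hold with $\gamma$ in place of $\mu$.
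\end{mainthm}

The window and the coupling $\kappa$ are arbitrary, but our constants diverge as $\eta\to\delta_0$. The theorem therefore does not settle the problem for the cubic NLS on $\T^3$.

The principal difficulty is step (ii). Step (iv) can absorb the rate $\log N\log\log N$, but not $(\log N)^{1+\epsilon}$. The standard random tensor estimate, which is the noncommutative Khintchine inequality applied twice, loses a factor $\log N$ and gives $(\log N)^2$. We avoid this loss by separating frequency regions in which the matrix is banded, nearly an isometry from a smaller space, or concentrated on rational directions of small height.

Several ingredients come from earlier work. The logarithmic stability mechanism is that of Yudovich \cite{Y} and of \cite{BB}. Uniqueness among solutions with dominated laws follows the point of view of \cite{DL,AF}. The measure is constructed by the variational method of \cite{BG}. The tensor norms are those of \cite{HP,DNY2}. The idea that the Khintchine logarithm disappears when crossing terms are small is taken from \cite{Tr,BBvH}.

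\section{Notation and preliminaries}

We write $\jb{f,g}=\operatorname{Re}\int f\bar g$, and $\|\cdot\|$ for the $L^2$ norm or an operator norm. Gradients refer to this real inner product. Constants may depend on $\eta$, and $N$ is assumed large. We shall use that
\begin{equation}\label{a}
|a(\Omega)|\lesssim\jb\Omega^{-1},\qquad\|a*f\|_{\ell^2(\Z)}\lesssim\|f\|_{\ell^2(\Z)} .
\end{equation}
The second bound holds because the periodization of $\eta$ is bounded. For a quadruple in \eqref{fourier} we set
\begin{equation}\label{q}
q=k-n=m-l\neq0,\qquad q'=m-k=l-n\neq0,\qquad\text{so that }\ \Omega=2q\cdot q' .
\end{equation}
If $\Omega$ and one of $q,q'$ are fixed, the other lies on a plane. If $\Omega$ and one of the pairs $(k,l)$, $(m,n)$ are fixed, the members of the other pair lie on a sphere.

We use freely that a Gaussian polynomial $P$ of degree $d$, with values in a normed space, satisfies $\|P\|_{L^r}\lesssim_dr^{d/2}\|P\|_{L^2}$ for $r\geq2$.

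\subsection{Lattice points}

The \emph{height} of $q\in\Z^3\setminus\{0\}$ is $\hgt(q)=|q|/\gcd(q)$.

\begin{lemma}\label{count}
Let $B,B'$ be balls of radii $X,Y\geq1$, with arbitrary centers.
\begin{enumerate}
\item[(i)] A plane with normal $q$ has $\lesssim X^2/\hgt(q)+X$ lattice points in $B$. A sphere has $\lesssim X^2$.
\item[(ii)] $\sum_{q\in B,\,q\neq0}\hgt(q)^{-1}\lesssim X^2$.
\item[(iii)] There are $\lesssim X^2Y^2$ pairs of nonzero lattice points $q\in B$, $q'\in B'$ with a given value of $q\cdot q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice points of the plane form a coset of a lattice of covolume $\hgt(q)$. Those in $B$ are either collinear, or are the vertices of a triangulation of their convex hull into triangles of area at least $\hgt(q)/2$. On a sphere, two coordinates leave at most two choices for the third. This gives (i).

There are $O(R^3)$ rational directions of height about $R$, and for $R\leq X$ each contains $O(X/R)$ lattice points of $B$. Summing over dyadic $R\leq X$ gives $O(X^2)$. Heights larger than $X$ contribute $O(X^3/X)$. This gives (ii).

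For (iii) we may assume $X\leq Y$. By (i) and (ii) the count is $\lesssim X^2Y^2+X^3Y$.
\end{proof}

By dyadic summation, for $D\geq2$, any $k$, and any plane or sphere $S$,
\begin{equation}\label{logs}
\sum_{n\in S,\,|n|\leq D}\jb n^{-2}\lesssim\log D,\qquad\sum_{n\neq k,\,|n|\leq D}\frac{\jb n^{-2}}{\hgt(k-n)}\lesssim\log D .
\end{equation}

\subsection{Gaussian matrices}

If the indices of an array $t$ are split into two groups $I$ and $J$, we write $\|t\|_{I\to J}$ for the operator norm of the resulting matrix. Such norms are estimated by the Schur test in the form
\begin{equation}\label{schur}
\big\|(b_{ij}s_it_j)\big\|^2\leq\Big(\sup_i\sum_j|b_{ij}|t_j^2\Big)\Big(\sup_j\sum_i|b_{ij}|s_i^2\Big).
\end{equation}

Let $Q(g)=Q(g,g)$ be a matrix valued quadratic form over the reals, with $Q(\cdot,\cdot)$ symmetric, and let $g'$ be an independent copy of $g$. Since $Q(g)-Q(g')$ has the law of $2Q(g,g')$, Jensen's inequality gives the decoupling bound
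\begin{equation}\label{dec}
\|Q(g)-\E Q\|_{L^p}\leq2\|Q(g,g')\|_{L^p}.
\end{equation}

\begin{lemma}\label{matrix}
Let $p\geq\log N$, and let all index sets have size $N^{O(1)}$. For a matrix $X=\sum_\alpha g_\alpha X_\alpha$ with entries indexed by $(k,l)$, put
$$
r_1=\Big\|\sum X_\alpha X_\alpha^*\Big\|^{1/2},\qquad r_2=\Big\|\sum X_\alpha^*X_\alpha\Big\|^{1/2}.
$$
\begin{enumerate}
\item[(i)] $\|X\|_{L^p}\lesssim\sqrt p\,(r_1+r_2)$.
\item[(ii)] The matrix $\sum t_{kl\alpha\beta}g_\alpha g'_\beta$ has $L^p$ norm
$$
\lesssim p\big(\|t\|_{k\to l\alpha\beta}+\|t\|_{k\alpha\to l\beta}+\|t\|_{k\beta\to l\alpha}+\|t\|_{k\alpha\beta\to l}\big).
$$
\item[(iii)] $\|X\|_{L^p}\lesssim r_1+p\,r_2+\sqrt{pz}$, where $z$ is the norm of the block matrix whose $(\beta,\alpha)$ block is $X_\alpha X_\beta^*$. Moreover $z\leq\|(X_\alpha)_{kl}\|_{kl\to\alpha}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
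Part (i) is the noncommutative Khintchine inequality \cite{LP}; see also \cite{Tr}. Note that $r_1$ and $r_2$ are the norms $k\to l\alpha$ and $k\alpha\to l$ of the array $(X_\alpha)_{kl}$. Part (ii) follows by applying (i) in $g$ and then in $g'$.

For (iii), apply \eqref{dec} and (ii) to $XX^*$, whose mean has norm $r_1^2$. The four norms of the array $X_\alpha X_\beta^*$ are at most $r_1r_2$, $r_2^2$, $z$ and $r_1r_2$. Hence
$$
\|X\|_{L^p}^2\lesssim r_1^2+p(r_1r_2+r_2^2+z).
$$
The block matrix defining $z$ is the composition of the array acting as $\beta\to(k',l)$ and the array acting as $(k,l)\to\alpha$, each tensored with an identity. This gives the last assertion.
\end{proof}

\section{A priori uniform bounds}

By \eqref{fourier}, the derivative of $\Pi_NF$ at $\Pi_Nu$ is the map $F_N'w=B_Nw+A_N\bar w$ on $E_N$, where
\begin{align}
(A_N)_{kl}&=\sum_{m,n}a(\Omega)u_mu_n-\kappa\delta_{kl}u_k^2,\label{A}\\
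(B_N)_{km}&=2\sum_{n,l}a(\Omega)u_n\overline{u_l}-2\kappa\delta_{km}|u_k|^2.\nonumber
\end{align}
The sums run over $m+n=k+l$, $m\ne k,l$, with all frequencies at most $N$. The map $F_N'$ is symmetric for the real inner product, and $B_N$ is Hermitian. The diagonal terms are controlled by
\begin{equation}\label{diag}
\big\|\sup_k|u_k|^2\big\|_{L^r(\gamma)}\lesssim r,\qquad r\ge2 .
\end{equation}
We begin with a rough bound.

\begin{lemma}\label{rough}
For every fixed $r<\infty$, $\|F_N'\|_{L^r(\gamma)}\lesssim N^{3/5}$.
\end{lemma}

\begin{proof}
The sums in \eqref{A} have mean zero, so we may use \eqref{dec} and Lemma \ref{matrix}(ii) with $p=\log N$. Fix one matrix index, one Gaussian index of the opposite side of the relation $m+n=k+l$, and $\Omega$. Then the other Gaussian index runs over a plane. By \eqref{a} and \eqref{logs}, the two norms that isolate a matrix index are thus $O((N\log N)^{1/2})$.

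For the other two norms use \eqref{schur}. When a row or column and $\Omega$ are fixed, the remaining Gaussian index runs over a plane or a sphere, and $\sum_{|\Omega|\lesssim N^2}|a(\Omega)|\lesssim\log N$. These norms are therefore $O(\log^2N)$.
\end{proof}

\begin{lemma}\label{tail}
The functions $V_N$ and $F(\Pi_Nu)$ converge in $L^r(\gamma)$ and $L^r(\gamma;H^{-1})$ respectively, for all $r<\infty$. For $N\leq N'\leq\infty$,
\begin{equation}\label{V}
\|V_{N'}-V_N\|_{L^2(\gamma)}\lesssim N^{-1/3}.
\end{equation}
If $\psi$ is a measurable function of $\Pi_Nu$ with values in the unit ball of $E_N$, then
\begin{equation}\label{cond}
\big\|\jb{\psi,F(\Pi_{N'}u)-F(\Pi_Nu)}\big\|_{L^4(\gamma)}\lesssim N^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the sum
$$
\sum|a(\Omega)|^2\jb k^{-2}\jb l^{-2}\jb m^{-2}\jb n^{-2}
$$
over the quadruples \eqref{q} whose largest frequency has size $D$. By symmetry we may take this frequency to be $l$. For fixed $k$, Lemma \ref{count}(iii) bounds the sum of $|a|^2\jb m^{-2}\jb n^{-2}$ by $O(\log^2D)$. The whole sum is therefore $O(D^{-1}\log^2D)$.

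This bounds the variance of the corresponding nondiagonal terms of $W$, and the mean square $H^{-1}$ norm of those of $F$. The diagonal terms converge absolutely, and $\|\mathcal M_{N'}-\mathcal M_N\|_{L^2}\lesssim N^{-1/2}$. The convergence statements and \eqref{V} follow.

For \eqref{cond}, let $N\leq D\leq D'\leq2D$, and condition on $\Pi_Du$. The polynomial $\jb{\psi,F(\Pi_{D'}u)-F(\Pi_Du)}$ has conditional mean zero, since $l\ne m,n$ in \eqref{fourier}. Its gradient in the new variables has norm at most $\|F_{D'}'\|$, and these variables have variance at most $D^{-2}$. The Gaussian Poincar\'e inequality, conditional hypercontractivity and Lemma \ref{rough} bound its $L^4$ norm by $O(D^{-2/5})$. Now sum over $D=2^jN$.
\end{proof}

\begin{proposition}\label{measure}
For every $1\leq r<\infty$, $\sup_N\int e^{-rV_N}d\gamma<\infty$.
\end{proposition}

\begin{proof}
Let $\gamma_N$ be the projection of $\gamma$ to $E_N$. We have
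$$
-\log\int e^{-rV_N}d\gamma=\min_\nu\Big(r\int V_N\,d\nu+\operatorname{Ent}(\nu|\gamma_N)\Big).
$$
By Talagrand's inequality \cite{Ta}, each $\nu$ is the law of $Y+h$, where $Y$ has law $\gamma_N$ and $\E\|h\|_{H^1}^2\leq\operatorname{Ent}(\nu|\gamma_N)$. Put
$$
Q(h)=\frac12\int\eta\|e^{is\Delta}h\|_4^4\,ds,\qquad\mathcal C=1+Q(h)+\|h\|_{H^1}^2 .
$$
By Young's inequality, it suffices to prove that
\begin{equation}\label{coerc}
|V_N(Y+h)-Q(h)|\leq K\,\mathcal C^{11/12},
\end{equation}
where $K$ denotes a function of $Y$ whose moments are bounded uniformly in $N$. Note that $\|h\|_2\lesssim\mathcal C^{1/4}$ and $\|h\|_{H^{2/3}}\lesssim\mathcal C^{5/12}$.

Expand $V_N(Y+h)$ in $h$. The quartic term is $Q(h)$. The constant term and the linear term $2\jb{F(Y)+2\kappa\mathcal M_NY,h}$ are covered by Lemma \ref{tail}. The cubic term is
$$
2\int\eta\,\jb{e^{is\Delta}Y,|f_s|^2f_s}\,ds,\qquad f_s=e^{is\Delta}h .
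$$
The norm of $e^{is\Delta}Y$ in $B^{-3/5}_{\infty,\infty}$ has bounded moments, and finite differences give
$$
\||f|^2f\|_{B^{2/3}_{1,\infty}}\lesssim\|f\|_4^2\|f\|_{H^{2/3}}.
$$
So the cubic term is at most $K\mathcal C^{11/12}$.

The quadratic term is $\jb{F_N'h,h}+2\kappa\mathcal M_N\|h\|^2+4\kappa\jb{Y,h}^2$. Its last two parts are at most $K\mathcal C^{5/6}$. For the first, let $M$ be dyadic and $D=\min(N,4M^{3/2})$. Lemma \ref{rough} bounds $\|F_D'\|$ by $O(M^{9/10})$ in $L^r$.

If $D<N$, the operator $\Pi_M(F_N'-F_D')\Pi_M$ is an average over $s$ of multiplication operators, up to unitary factors and complex conjugation. The multipliers are the changes in $\Pi_{2M}(e^{is\Delta}Y)^2$ and in the mean free part of $\Pi_{2M}|e^{is\Delta}Y|^2$ between the two cutoffs. They have pointwise variance $O(M^3/D)$. By hypercontractivity and Bernstein's inequality, their suprema are $O(M^{4/5})$ in $L^r$.

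Hence $\|\Pi_MF_N'\Pi_M\|\leq KM^{19/20}$ for all dyadic $M$, and $|\jb{F_N'h,h}|\leq K\|h\|_2\|h\|_{H^1}$. This proves \eqref{coerc}.
\end{proof}

By Jensen's inequality $Z_N\gtrsim1$. So the densities $d\mu_N/d\gamma$ are bounded in every $L^r(\gamma)$ and converge to a positive limit, which defines $\mu=\mu_\infty$. By \eqref{V} and hypercontractivity, $\gamma(|V_{N'}-V_N|>1)\lesssim e^{-cN^{1/6}}$. For $N\leq N'\leq\infty$ and $G\geq0$ we obtain
\begin{equation}\label{compare}
\|\mu_{N'}-\mu_N\|_{TV}\lesssim N^{-1/3},\qquad\int G\,d\mu_{N'}\lesssim\int G\,d\mu_N+e^{-cN^{1/6}}\sup G .
\end{equation}

\begin{lemma}\label{paths}
For $T<\infty$ and $\sigma<-\frac12$, uniformly in $N$,
$$
\int\Big(\sup_{|t|\leq T}\|u_N(t)\|_{H^\sigma}+\|\partial_tu_N\|_{L^2([-T,T];H^{-3})}\Big)d\mu_N\lesssim1 .
$$
\end{lemma}

\begin{proof}
The second bound follows from \eqref{trunc}, invariance and Lemma \ref{tail}. For the first, let $y(t)=\|(\Pi_{2D}-\Pi_D)u_N(t)\|$. By invariance, $y(t)$ and $y'(t)$ have $L^r(\mu_N)$ norms $O(D^{1/2})$ and $O(D)$. Since $\sup y^r\lesssim\int(y^r+y^{r-1}|y'|)\,dt$, the $L^r$ norm of $\sup y$ is $O(D^{1/2+1/(2r)})$. Take $r$ large and sum over dyadic $D$.
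\end{proof}

\section{The nonlinear term}

Let $w$ solve the linearization of \eqref{trunc} along $u_N$. The Hermitian operators $-\Delta$ and $B_N$ do not change its norm, so
\begin{equation}\label{growth}
\Big|\frac d{dt}\|w\|\Big|\leq\|A_N(u_N(t))\|\,\|w\| .
\end{equation}
The main estimate of the paper is the following.

\begin{proposition}\label{main}
For $\log N\leq p\leq2\log N$,
$$
\|A_N\|_{L^p(\gamma)}\lesssim p\log p .
$$
\end{proposition}

We first make some reductions. By \eqref{diag} and \eqref{dec}, it is enough to bound the matrix
\begin{equation}\label{Adec}
\sum_{m,n}t_{klmn}\,g_mg_n',\qquad t_{klmn}=\frac{a(\Omega)}{\jb m\jb n},
\end{equation}
where $t$ is supported on the quadruples \eqref{q} with frequencies at most $N$. We write $u_n'=g_n'/\jb n$.

Let $D(k)$ be the smallest power of $2$ that is at least $\jb k$. The array $t$ is symmetric in $(m,n)$ and in $(k,l)$. We may therefore restrict it to
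$$
D(n)\leq D(m),\qquad D(k)\leq D(l).
$$
The versions with strict inequalities are treated identically.

Suppose first that $D(m)/D(l)\notin[\frac18,8]$, and let $D$ be the larger of $D(m)$ and $D(l)$. Then $|\Omega|\gtrsim D^2$, so $|a(\Omega)|\lesssim D^{-2}$. Since $\sum_{|n|\leq D}\jb n^{-2}\lesssim D$, all four norms in Lemma \ref{matrix}(ii) are $O(D^{-1})$. After summation over $D$, these terms contribute $O(p)$.

For the remaining terms fix $|i|\leq3$ and put $L=p^{10}$. For dyadic $M$, consider the part of \eqref{Adec} with
$$
D(m)=M,\qquad D(l)=2^iM,
$$
and write it as $A^M_{\rm near}+A^M_{\rm far}$, according to whether $D(k)>M/L$ or $D(k)\leq M/L$. We shall prove that
\begin{align}
\|A^M_{\rm near}\|_{L^p}&\lesssim p\sqrt{\log p},\label{near}\\
\|A^M_{\rm far}\|_{L^p}&\lesssim\sqrt{p\log p}.\label{far}
\end{align}

These bounds imply the proposition. There are $O(p)$ values of $M$, and different values involve disjoint sets of columns. Each row occurs in $O(\log p)$ of the near matrices. Hence
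$$
\Big\|\sum_MA^M_{\rm near}\Big\|\lesssim\sqrt{\log p}\,\max_M\|A^M_{\rm near}\|,\qquad\Big\|\sum_MA^M_{\rm far}\Big\|^2\leq\sum_M\|A^M_{\rm far}\|^2 .
$$
Taking a maximum of $O(p)$ random variables costs only a constant in $L^p$. Both sums are therefore $O(p\log p)$ in $L^p$.

\section{Multilinear estimates (I)}

We shall condition on $g'$ in \eqref{Adec}. In this section we estimate the resulting parameters $r_1$ and $r_2$ of Lemma \ref{matrix}.

Let $\mathcal S$ be any set of pairs $(k,n)$ with $k\neq n$ and $|k|,|n|\leq N$. Define
$$
(\Sigma_{\mathcal S}w)(q,\omega)=\hgt(q)^{-1/2}\sum_{\substack{(k,n)\in\mathcal S\\ k-n=q,\ 2k\cdot q=\omega}}u_n'w_k,\qquad q\neq0,\ \omega\in\Z .
$$

\begin{lemma}\label{sigma}
Uniformly in $\mathcal S$, $\|\Sigma_{\mathcal S}\|_{L^p}\lesssim\sqrt{p\log p}$.
\end{lemma}

\begin{proof}
Write $\Sigma_{\mathcal S}=\sum_ng_n'\Sigma_n$. Each $\Sigma_n$ has at most one nonzero entry in any row or column. So $\sum\Sigma_n^*\Sigma_n$ and $\sum\Sigma_n\Sigma_n^*$ are diagonal, with norms
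$$
s_1^2=\sup_k\sum_n\frac{\jb n^{-2}}{\hgt(k-n)},\qquad s_2^2=\sup_{q,\omega}\frac1{\hgt(q)}\sum_{2(n+q)\cdot q=\omega}\jb n^{-2},
$$
where the sums are restricted by $\mathcal S$. By \eqref{logs}, $s_1^2,s_2^2\lesssim p$. Put $R=p^4$ and $L_0=p^{20}$, and split $\mathcal S$ into three parts.

\smallskip\noindent
\emph{Case 1}: $|n|\leq L_0$. Now \eqref{logs} gives $s_1^2,s_2^2\lesssim\log p$, and Lemma \ref{matrix}(i) gives the claim.

\smallskip\noindent
\emph{Case 2}: $|n|>L_0$ and $\hgt(q)>R$. We apply Lemma \ref{matrix}(iii) to $\Sigma_{\mathcal S}^*$. Then $r_1=s_1\lesssim\sqrt p$ and $r_2=s_2\lesssim\sqrt{p/R}$.

The matrix defining $z$ has rows $(k,\tilde n)$ and columns $(\tilde k,n)$. Its entries are at most $R^{-1}\jb n^{-1}\jb{\tilde n}^{-1}$, and they vanish unless
$$
k-n=\tilde k-\tilde n,\qquad(n-\tilde n)\cdot(k-n)=0 .
$$
For a fixed row, $n$ determines the column and lies on a sphere. The same holds with rows and columns exchanged. By \eqref{schur} and \eqref{logs}, $z\lesssim p/R$. This part is therefore $O(\sqrt p)$.

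\smallskip\noindent
\emph{Case 3}: $|n|>L_0$ and $\hgt(q)\leq R$. We apply Lemma \ref{matrix}(iii) to $\Sigma_{\mathcal S}$ itself, so that $r_1=s_2\lesssim\sqrt p$. The vectors of height at most $R$ lie on $O(R^3)$ lines, and on any line $\sum_{|n|>L_0}\jb n^{-2}\lesssim L_0^{-1}$. Hence $r_2^2=s_1^2\lesssim R^3/L_0$.

The matrix defining $z$ has rows $(q,\omega,\tilde n)$ and columns $(\tilde q,\tilde\omega,n)$. Its entries are at most $\jb n^{-1}\jb{\tilde n}^{-1}$, and they vanish unless
$$
n+q=\tilde n+\tilde q=:k,\qquad\omega=2k\cdot q,\qquad\tilde\omega=2k\cdot\tilde q .
$$
For a fixed row, $n$ determines the column and lies on one of $O(R^3)$ lines. The same holds with rows and columns exchanged. By \eqref{schur}, $z\lesssim R^3/L_0$. This part is also $O(\sqrt p)$.
\end{proof}

\begin{lemma}\label{levelone}
Write $A^M_{\rm near}$ or $A^M_{\rm far}$ as $\sum_mg_mX_m$, where the $X_m$ depend on $g'$. Then
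$$
\|r_1\|_{L^p}+\|r_2\|_{L^p}\lesssim\sqrt{p\log p}.
$$
\end{lemma}

\begin{proof}
We have
$$
r_1^2=\sup_{\|w\|=1}\sum_{m,l}\jb m^{-2}\Big|\sum_{k\neq m}a(2m\cdot q-2k\cdot q)\,u'_{k-q}w_k\Big|^2,\qquad q=m-l\neq0 .
$$
Apart from $k\ne m$, the restrictions in the inner sum say that $(k,k-q)$ belongs to a fixed set $\mathcal S$. Restoring the term $k=m$ changes $r_1$ by at most $CM^{-1}\|\Pi_{8M}u'\|$, which is $O(\sqrt p)$ in $L^p$.

The inner sum then equals
$$
\hgt(q)^{1/2}\big(a*(\Sigma_{\mathcal S}w)(q,\cdot)\big)(2m\cdot q).
$$
Since $\hgt(q)\leq|q|\lesssim M$, Lemma \ref{count}(i) gives, for every $\omega$,
$$
\sum_{D(m)=M,\ 2m\cdot q=\omega}\jb m^{-2}\lesssim\frac1{\hgt(q)}+\frac1M\lesssim\frac1{\hgt(q)} .
$$
By \eqref{a}, the modified sum is $O(\|\Sigma_{\mathcal S}w\|^2)$, and Lemma \ref{sigma} applies. For $r_2$, exchange $k$ with $l$ and $q$ with $q'$.
\end{proof}

Lemma \ref{matrix}(i), applied conditionally on $g'$, now gives \eqref{near}.

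\section{Multilinear estimates (II)}

It remains to prove \eqref{far}, where the factor $\sqrt p$ of Lemma \ref{matrix}(i) cannot be afforded. Let $t$ be the array of $A^M_{\rm far}$ and put $K=M/L$. We may assume $K\geq1$. On the support of $t$,
$$
|k|\leq K,\qquad|m|\approx|l|\approx M,\qquad|n|\leq M .
$$

\begin{lemma}\label{small}
The four norms $\|t\|_{kmn\to l}$, $\|t\|_{kln\to m}$, $\|t\|_{km\to ln}$ and $\|t\|_{kl\to mn}$ are $O(p^{-4})$.
\end{lemma}

\begin{proof}
Any three of the indices determine the fourth. So the square of the first norm is $\sup_l\sum_{k,m,n}|t|^2$, and similarly for the second. In estimating these two we fix $\Omega$, which is permitted since $a\in\ell^2$, and we fix the dyadic size $Y=D(n)$.

Let $l$ be given. For each $n$, the frequency $k$ lies on a plane with normal $l-n$. By Lemma \ref{count} there are $\lesssim K^2Y^2+KY^3$ pairs $(k,n)$. Hence
$$
\|t\|_{kmn\to l}^2\lesssim M^{-2}\sum_{Y\leq M}(K^2+KY)\lesssim p/L .
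$$

Let $m$ be given. We count the pairs $(k,n)$ with $(k-n)\cdot(m-k)=\Omega/2$. For each $k$, the frequency $n$ lies on a plane with normal $m-k$. If $k$ is restricted to a ball of radius $X\lesssim Y$, Lemma \ref{count} therefore gives $\lesssim X^2Y^2$ pairs. For $K\leq Y$ the count is thus $\lesssim K^2Y^2$.

If $K>Y$, the equation implies
$$
k\cdot m-|k|^2=\Omega/2+O(YM).
$$
On $|k|\leq K$, the left side is monotone with slope $\gtrsim M$ in a coordinate in which $m$ is largest. The admissible $k$ are therefore covered by $O((K/Y)^2)$ balls of radius $O(Y)$. Each ball contributes $O(Y^4)$ pairs, so the count is again $\lesssim K^2Y^2$. Hence
$$
\|t\|_{kln\to m}^2\lesssim p\,(K/M)^2=p/L^2 .
$$

For the last two norms we use \eqref{schur}, together with $\sum_\Omega|a(\Omega)|\lesssim p$. Given $(l,n)$ and $\Omega$, the frequency $k$ lies on a plane and takes $O(K^2)$ values. Given $(k,m)$ and $\Omega$, the frequency $n$ lies on a plane, and \eqref{logs} applies. Thus
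$$
\|t\|_{km\to ln}^2\lesssim(pK^2M^{-2})\,p^2=p^3/L^2 .
$$
Given $(m,n)$ and $\Omega$, the frequency $k$ lies on a sphere and takes $O(K^2)$ values. Given $(k,l)$ and $\Omega$, the frequency $n$ lies on a sphere. Thus
$$
\|t\|_{kl\to mn}^2\lesssim(pK^2)(p^2M^{-2})=p^3/L^2 .
$$
Since $L=p^{10}$, the lemma follows.
\end{proof}

Write $A^M_{\rm far}=\sum g_mX_m$, and let $\rho=\|(X_m)_{kl}\|_{kl\to m}$. Both $r_2$ and $\rho$ are operator norms of Gaussian series in $g'$. By Lemma \ref{matrix}(i) and Lemma \ref{small},
\begin{align*}
\|r_2\|_{L^p}&\lesssim\sqrt p\,\big(\|t\|_{km\to ln}+\|t\|_{kmn\to l}\big)\lesssim p^{-3},\\
\|\rho\|_{L^p}&\lesssim\sqrt p\,\big(\|t\|_{kl\to mn}+\|t\|_{kln\to m}\big)\lesssim p^{-3}.
\end{align*}
Lemma \ref{matrix}(iii), applied conditionally on $g'$, and Lemma \ref{levelone} now give
$$
\|A^M_{\rm far}\|_{L^p}\lesssim\|r_1\|_{L^p}+p\|r_2\|_{L^p}+\sqrt p\,\|\rho\|_{L^p}\lesssim\sqrt{p\log p}.
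$$
This is \eqref{far}, and the proof of Proposition \ref{main} is complete.

\section{Further probabilistic considerations}

The difference of two truncated solutions is not small in $L^2$, so \eqref{growth} cannot be applied to it directly. We apply it to gradients of observables.

Let $N'\leq\infty$. We call a random path $v$ an \emph{$N'$-solution with constant $C_0$} if it solves the equation truncated at $N'$, and if at each time its law is at most $C_0$ times the projection of $\mu_{N'}$. For $N'=\infty$ the equation is \eqref{eq} and there is no projection. In particular, $u_{N'}$ is an $N'$-solution with constant $1$ when $\phi$ has law $\mu_{N'}$.

We call a real function $f$ on $E_N$ \emph{$N$-regular} if
$$
|f|\leq1,\qquad\operatorname{Lip}(f)\leq N^{12},\qquad\|\nabla f\|_{L^2(\mu_N)}\leq N^{1/8}.
$$
We identify $f$ with $f\circ\Pi_N$.

\begin{proposition}\label{step}
There is $c_0>0$ with the following property. Let $M$ be large, $N=M^2$, and $|t|\leq c_0/\log\log N$. For every $M$-regular $f$ there is an $N$-regular $f_*$ such that
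$$
\E\big|f(v(t_0+t))-f_*(v(t_0))\big|\lesssim C_0N^{-1/5}
$$
for every $N'\geq N$ and every $N'$-solution $v$ with constant $C_0$ on the interval between $t_0$ and $t_0+t$.
\end{proposition}

\begin{proof}
We take $t_0=0$ and $t>0$, the other cases being identical, and we write $\Phi_s=\Phi^N_s$ in this proof. On $E_N$ define
$$
\Xi(u)=\frac{\|u\|}N+\frac{200}{\log N}\int_0^t\|A_N(\Phi_su)\|\,ds,\qquad\chi=\min\{1,(2-\Xi)_+\}.
$$
Let $p=\log N$. By Proposition \ref{main}, the bound on $d\mu_N/d\gamma$, and invariance, the second term of $\Xi$ has $L^p(\mu_N)$ norm $O(c_0)$. Choosing $c_0$ small, we obtain
\begin{equation}\label{bad}
\mu_N(\Xi\geq1)\lesssim N^{-20}.
\end{equation}

On $\{\Xi\leq2\}$, inequality \eqref{growth} bounds $D\Phi_s$ and its inverse by $N^{1/100}$ for $0\leq s\leq t$. Also $\|DA_N(u)\|\lesssim N^3\|u\|$, and $\|u\|\leq2N$ is conserved. Put
$$
f_*=\chi\cdot(f\circ\Phi_t),\qquad G_s=f_*\circ\Phi_{-s}.
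$$
These functions are locally Lipschitz, and for almost every $u$,
$$
\|\nabla G_s(\Phi_su)\|\lesssim N^{1/50}\|\nabla f(\Phi_tu)\|+N^5\,1_{\{1\leq\Xi(u)\leq2\}} .
$$
By \eqref{compare}, $\|\nabla f\|_{L^2(\mu_N)}\lesssim N^{1/16}$, and $\operatorname{Lip}(f)\leq N^6$. Invariance and \eqref{bad} now show that every $G_s$ is $N$-regular. In particular $f_*=G_0$ is. By \eqref{compare} again,
$$
\|\nabla G_s\|_{L^2(\mu_{N'})}\lesssim N^{1/8}.
$$

The path $s\mapsto\Phi_{-s}\Pi_Nv(s)$ is absolutely continuous, and at each time its law has a density. Almost surely, $f_*$ is therefore differentiable at this point for almost every $s$. The chain rule gives
$$
\frac d{ds}G_s(v(s))=\big\langle\nabla G_s(v(s)),-i\big(F(\Pi_{N'}v(s))-F(\Pi_Nv(s))\big)\big\rangle .
$$
The vector $\psi=i\nabla G_s/\|\nabla G_s\|$, taken to be $0$ where the gradient vanishes, depends only on the frequencies up to $N$. The Cauchy--Schwarz inequality, the bound on $d\mu_{N'}/d\gamma$, and \eqref{cond} yield
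$$
\E\Big|\frac d{ds}G_s(v(s))\Big|\lesssim C_0N^{1/8}N^{-1/3}\leq C_0N^{-1/5}.
$$
Finally, $G_t=f$ outside the set $\{\Xi\circ\Phi_{-t}>1\}$. This set has $\mu_{N'}$-measure $O(N^{-20})$ by \eqref{bad} and \eqref{compare}. Integrating in $s$ completes the proof.
\end{proof}

\section{Proof of the theorem}

Fix $T$ and a large integer $N_0$, and put $N_j=N_0^{2^j}$ and $\lambda=\log\log N_0$. Then
$$
\sum_{j=1}^J\frac{c_0}{\log\log N_j}\geq c_0\log\frac{J+\lambda+1}{\lambda+1}.
$$
The sum exceeds $T$ for some $J\leq C_T\lambda$. For this $J$ we have $\log N_J\leq(\log N_0)^{C_T'}$.

Let $|t|\leq T$, and let $f$ be $N_0$-regular. Apply Proposition \ref{step} with $N=N_1,\dots,N_J$ in turn, moving from time $t$ back to time $0$. We obtain a function $f^t$ on $E_{N_J}$ such that
\begin{equation}\label{key}
\E\big|f(v(t))-f^t(v(0))\big|\lesssim C_0N_0^{-1/5}
\end{equation}
for every $N'\geq N_J$ and every $N'$-solution $v$ with constant $C_0$. The function $f^t$ does not depend on $N'$ or on $v$.

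\smallskip\noindent
\emph{Convergence.} Given a large $N$, choose $N_0$ with $\log N_0\approx(\log N)^{1/C_T'}$ and $N_J\leq N$. Let $N'\geq N$ be finite. Apply \eqref{key} to $u_N$ under $\mu_N$ and to $u_{N'}$ under $\mu_{N'}$. By \eqref{compare}, both estimates hold under $\mu$ as well, so
$$
\int|f(u_N(t))-f(u_{N'}(t))|\,d\mu\lesssim N_0^{-1/5}.
$$
For $|k|\leq N_0$, take for $f$ the real or imaginary part of $N_0^{-1/100}u_k$, truncated to $[-1,1]$. The Fourier coefficients of $u_N(t)$ have bounded moments under $\mu_N$. Chebyshev's inequality therefore gives
\begin{equation}\label{mode}
\mu\big(|u_N(t)_k-u_{N'}(t)_k|>N_0^{-1/20}\big)\lesssim N_0^{-1/10}.
\end{equation}

Let $s<\sigma<-\frac12$ and $\epsilon=10^{-3}$. Use \eqref{mode} for all $|k|\leq N_0^\epsilon$ and all $t$ in a grid of mesh $N_0^{-10\epsilon}$. Use Lemma \ref{paths} and \eqref{compare} for the higher frequencies and for the times between grid points. For some $c>0$, we obtain
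$$
\mu\Big(\sup_{|t|\leq T}\|u_N(t)-u_{N'}(t)\|_{H^s}>N_0^{-c}\Big)\lesssim N_0^{-c},
$$
uniformly in $N'\geq N$. These bounds are summable over $N=2^j$. So $u_{2^j}$ converges almost surely in $C([-T,T];H^s)$, for all $T$ and all $s<-\frac12$. We call the limit $u(t)=\Phi_t\phi$. Letting $N'\to\infty$ gives (1).

\smallskip\noindent
\emph{Invariance and the equation.} For fixed $M$, the law of $\Pi_Mu_N(t)$ tends to the projection of $\mu$, by \eqref{compare} and the invariance of $\mu_N$. Hence $u(t)$ has law $\mu$.

For $|k|\leq M\leq N$, estimate \eqref{cond} shows that
$$
F(u_N(t))_k-F(\Pi_Mu_N(t))_k\qquad\text{and}\qquad F(u(t))_k-F(\Pi_Mu(t))_k
$$
are $O(M^{-1/3})$ in $L^1(\mu_N)$ and $L^1(\mu)$ respectively. The map $F(\Pi_M\,\cdot)_k$ is continuous. Letting $N\to\infty$ and then $M\to\infty$, we pass to the limit in probability in the integrated form of \eqref{trunc}. Thus $u$ solves \eqref{eq}, and it is an $\infty$-solution with constant $1$.

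\smallskip\noindent
\emph{Uniqueness and the group law.} Let $v$ be as in (3). Both $v$ and $t\mapsto\Phi_t(v(0))$ are $\infty$-solutions with constant $C_0$, and they agree at time $0$. Apply \eqref{key} to each of them, with $f$ a fixed Lipschitz function of one Fourier coefficient, bounded by $1$. Letting $N_0\to\infty$ gives $f(v(t))=f(\Phi_t(v(0)))$ almost surely. This proves (3). Applying (3) to $v(t)=\Phi_{t+t'}\phi$ gives the group law in (2).

\smallskip\noindent
\emph{The resonant case.} Here \eqref{trunc} also conserves $\|\nabla u\|_2$, so it preserves the projection of $\gamma$. Sections 7 and 8 and Lemma \ref{paths} use only the invariance of $\mu_N$, the bounds on its density, and \eqref{compare}. They therefore apply with $\mu_N=\mu=\gamma$. This completes the proof of the theorem. \qed

\end{document}
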